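\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{Im}
\def\phi{\varphi}

\begin{document}
\title[Nodal domains and random wave limits]{Number of nodal domains and random wave limits of eigenfunctions of negatively curved surfaces with a random density}
\author{Claude}
\date{Autonomous unpublished manuscript}

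\begin{abstract}
We multiply the area measure of a closed negatively curved surface by a random density. The density is H\"older continuous, smooth away from one point, and equal to $1$ outside an arbitrarily small disc. It is chosen once and does not depend on the energy. We prove two almost sure results for a density one subsequence of any orthonormal eigenbasis of the resulting Laplacian. First, the eigenfunctions converge locally, on the whole surface, to Berry's Gaussian random wave. Second, the number of nodal domains of the $j$-th eigenfunction is asymptotic to a universal positive constant times $j$. No symmetry of the surface is assumed. The main deterministic ingredient is that the products of eigenfunctions from a logarithmic spectral window are uniformly linearly independent on every open set.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected $C^\infty$ surface of negative curvature, scaled to have area $1$. For a continuous real function $f$, let
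\[
\Delta_f\phi=e^{-2f}\operatorname{div}(e^{2f}\nabla\phi)
\]
be the Laplacian of $g$ with respect to the measure $e^{2f}dx$, defined by its quadratic form. Let $\{\phi_j\}$ be a real orthonormal basis of $L^2(e^{2f}dx)$ with
\[
-\Delta_f\phi_j=\lambda_j^2\phi_j,\qquad 0=\lambda_0<\lambda_1\le\cdots,
\]
and let $N(\phi_j)$ be the number of components of $\{\phi_j\neq0\}$. The principal symbol of $\Delta_f$ does not involve $f$, so the underlying classical system is always the geodesic flow of $g$. For chaotic systems of this kind, Berry \cite{Be} predicted that $\phi_j$ looks like a Gaussian random wave at the scale of the wavelength, and Bogomolny--Schmit \cite{BS} predicted that $N(\phi_j)/j$ has a universal positive limit. In this article we prove both predictions, along a subsequence of density one, for a random $f$ supported in an arbitrarily small disc.

To define $f$, let $\{e_i\}$ be a real orthonormal eigenbasis of the Laplace--Beltrami operator, $-\Delta e_i=\mu_i^2e_i$. Fix a point $x_0$, real functions $\chi_1,\chi_2,\ldots\in C^\infty(M)$, each equal to $1$ near $x_0$, and numbers $0=R_1<R_2<\cdots$. With independent standard Gaussians $\gamma_i$, $i\geq 1$, put
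\begin{equation}\label{f}
f=\sum_{n\ge1}\chi_n\sum_{R_n\le\mu_i<R_{n+1}}c_i\gamma_ie_i,
\qquad c_i=\mu_i^{-3/2}\big(\log(2+\mu_i)\big)^{-20}.
\end{equation}
We always assume that $R_n$ increases sufficiently fast; the conditions are given in \S\ref{s:proof}. Then $f\in C^{1/2}(M)$ almost surely, and $\|f\|_{C^{1/2}}$ is as small as we like with positive probability. If all the $\chi_n$ are equal, the numbers $R_n$ play no role. If the supports of the $\chi_n$ shrink to $x_0$, then $f$ is $C^\infty$ on $M\setminus\{x_0\}$.

Berry's random wave is the centered Gaussian field $F$ on $\R^2$ with $\E F(y)F(y')=J_0(|y-y'|)$. Fix a triangulation of $M$ and linear isometries $\iota_x:\R^2\to T_xM$ which depend smoothly on $x$ in each open triangle. We use the formulation of Berry's conjecture due to Abert--Bergeron--Le Masson \cite{ABL} and Ingremeau \cite{I}, in which a fixed eigenfunction is viewed from a random point.

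\begin{theorem}\label{t:berry}
For almost every $f$ and every orthonormal eigenbasis $\{\phi_j\}$ of $\Delta_f$, there is a set $\mathcal A\subset\mathbb N$ of density one with the following property. If $U\subset M$ has positive area and $x$ is uniformly distributed in $U$, then the random function
\[
y\longmapsto e^{f(x)}\phi_j\big(\exp_x(\iota_xy/\lambda_j)\big)
\]
converges in law to $F$, in the topology of locally uniform convergence, as $j\to\infty$ in $\mathcal A$.
\end{theorem}

The set $U$ may lie far from the support of $f$, where $\phi_j$ solves the unperturbed equation $-\Delta\phi_j=\lambda_j^2\phi_j$.

The closest earlier result in negative curvature is due to Ingremeau--Vogel \cite{IV}. They obtain the random wave from Lagrangian states propagated by a Laplacian with a random perturbation which depends on the semiclassical parameter. Their theorem does not concern eigenfunctions. Chatterjee--Galkowski \cite{CG} produce quantum unique ergodicity by small random perturbations, which are not local operators. On the flat square torus, Bourgain \cite{Bo} and Buckley--Wigman \cite{BW} obtain Gaussian behaviour and nodal asymptotics for suitably chosen elements of large eigenspaces. Theorem \ref{t:berry} concerns a single differential operator and leaves no freedom to choose the eigenfunctions.

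\subsection{Products of eigenfunctions}

The influence of a small disc on the eigenfunctions comes from the following deterministic fact. Write $\Pi_I$ for the spectral projector of $\sqrt{-\Delta}$ onto an interval $I$.

\begin{theorem}\label{t:riesz}
Let $\chi\in C^\infty(M)$ equal $1$ near some point, and let $I\subset(0,2)$ be an interval of positive length. There is $C$ such that for large $\lambda$, and every real symmetric matrix $(\alpha_{ik})$ indexed by $\{i:|\mu_i-\lambda|\le(\log\lambda)^{-2}\}$,
\[
\sum_{i,k}\alpha_{ik}^2\le C\Big\|\Pi_{\lambda I}\Big(\chi\sum_{i,k}\alpha_{ik}e_ie_k\Big)\Big\|_{L^2}^2 .
\]
\end{theorem}

By duality, every symmetric matrix on this window is the compression of a potential supported in $\operatorname{supp}\chi$. This lets us split off from $f$ an independent summand which acts on the window as a matrix from the Gaussian orthogonal ensemble (GOE). The proof of Theorem \ref{t:riesz} combines the control theorem of Dyatlov--Jin--Nonnenmacher \cite{DJN} with the observation behind Zygmund's $L^4$ inequality \cite{Zy}: a nonzero vector in the plane is a sum of two unit vectors in at most one way, up to order.

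\subsection{Counting nodal domains}

Courant's theorem gives $N(\phi_j)\le j+1$. There is no lower bound valid for all eigenfunctions on all surfaces, by the examples of Stern and Lewy. The known lower bounds for chaotic surfaces rest on an idea of Ghosh--Reznikov--Sarnak \cite{GRS}, who count sign changes along the axis of a reflection. Our starting point is the following theorem, in which $f=0$.

\begin{theorem}[Jung--Zelditch \cite{JZ}]
Suppose that $M$ has an orientation-reversing isometric involution whose fixed set separates $M$. Then $N(\phi_j)\to\infty$ along a density one subsequence of any orthonormal basis of even, or of odd, eigenfunctions.
\end{theorem}

Zelditch \cite{Z2} obtained a logarithmic rate, and Jang--Jung \cite{JJ} treated the full sequence under quantum unique ergodicity. These arguments see only the nodal domains meeting one curve, which are expected to be about $\sqrt j$ in number. The companion question in \cite{JZ}, on the growth of the number of critical points, has been answered by Gu--Yau \cite{GY} for all closed orientable surfaces other than the torus.

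For the random wave, Nazarov--Sodin \cite{NS} proved that the limit
\[
\nu=\lim_{R\to\infty}\frac{\E\,\#\{\text{nodal domains of $F$ contained in }B(0,R)\}}{\pi R^2}
\]
exists and is positive. We show that the same constant governs the eigenfunctions of $\Delta_f$.

\begin{theorem}\label{t:nodal}
For almost every $f$ and every orthonormal eigenbasis $\{\phi_j\}$ of $\Delta_f$, there is a set $\mathcal A\subset\mathbb N$ of density one such that
\[
\lim_{\substack{j\to\infty\\ j\in\mathcal A}}\frac{N(\phi_j)}{j}=4\pi\nu>0 .
\]
\end{theorem}

\begin{remark}
The proofs need $f$ to be singular at one point at least. They do not settle the case $f=0$, or the case of a generic smooth metric, and they do not remove the exceptional set of indices. The exponent $20$ in \eqref{f} has not been optimized.
\end{remark}

Throughout, $\lambda$ is large, $h=1/\lambda$ and $\ell=\log\lambda$. Norms of functions without a subscript are $L^2(dx)$ norms, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. We write $\cE_\mu$ for the range of $\Pi_{[\mu-1,\mu+1]}$, and $\W'$ for the range of $P'=\Pi_{[\lambda-\ell^{-2},\lambda+\ell^{-2}]}$. We often use H\"ormander's bound
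\begin{equation}\label{weyl}
\sum_{|\mu_i-\mu|\le1}e_i(x)^2\lesssim 1+\mu .
\end{equation}

\section{Products of eigenfunctions on surfaces}\label{s:prod}

We use the semiclassical calculus of \cite{Zw}. A \emph{cutoff} is a compactly microlocalized pseudo-differential operator of order zero. The following is Theorem 2 of \cite{DJN}.

\begin{theorem}[\cite{DJN}]\label{t:djn}
If the cutoff $B$ is elliptic at some point of $S^*M$, then for small $h$ and all $u\in H^2(M)$,
\[
\|u\|\le C\|Bu\|+Ch^{-1}\log(1/h)\,\|(h^2\Delta+1)u\| .
\]
\end{theorem}

In particular $\|u\|\lesssim\|Bu\|$ for $u\in\W'$.

For a smooth function $\alpha$ on $M\times M$ put $\alpha^\flat(x)=\alpha(x,x)$. By non-stationary phase, frequencies add under restriction to the diagonal. That is, for cutoffs $B,B_1,B_2$,
\begin{equation}\label{add}
B\big((B_1\otimes B_2)\alpha\big)^\flat=O(h^\infty)\|\alpha\|
\end{equation}
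unless $(x,\xi_1+\xi_2)\in\mathrm{WF}_h(B)$ for some $(x,\xi_i)\in\mathrm{WF}_h(B_i)$.

\subsection{The upper bound}

The next lemma is a form of the standard transversal bilinear estimate. We give the proof because it is also the first half of the proof of Theorem \ref{t:riesz}.

\begin{lemma}\label{l:upper}
Let $\chi\in C^\infty(M)$. If $\mu,\mu'\in[0.9\lambda,1.1\lambda]$ and $\alpha\in\cE_\mu\otimes\cE_{\mu'}$, then
$\|\Pi_{[1.2\lambda,1.6\lambda]}(\chi\alpha^\flat)\|\lesssim\|\alpha\|$.
\end{lemma}

\begin{proof}
Fix a nonzero covector $\xi$ at a point $x_*$. Choose coordinates $(t,z)$ centered at $x_*$ in which the geodesic of $\xi$ is transversal to $\{t=0\}$, and let $\zeta_*$ be the $dz$ component of $\xi$. Microlocally near $(x_*,\xi)$, and uniformly for $r$ near $|\xi|$, the operator $-h^2\Delta-r^2$ factors modulo $O(h^\infty)$ as an elliptic operator times
\[
hD_t-\cP(t,z,hD_z),
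\]
where $\cP$ has real principal symbol. Let $U(t,s)$ be the propagator of this first order operator; it is uniformly bounded on $L^2(\R)$. Put $\cU v(t,\cdot)=U(t,0)v$. For $v$ microlocalized near $(0,\zeta_*)$ and small $t$, the WKB construction gives, modulo $O(h^\infty)$,
\[
\cU v(x)=(2\pi h)^{-1/2}\int e^{iS(x,\zeta)/h}b(x,\zeta;h)\hat v(\zeta)\,d\zeta .
\]
Here $\hat v$ is the unitary semiclassical Fourier transform, $b$ is elliptic, $|d_xS|=r$, and $S=z\zeta$ at $t=0$. Thus $\partial_\zeta d_xS$ is a nonzero tangent vector to the circle of radius $r$ at $d_xS$.

Let $B$ be a cutoff supported near $(x_*,\xi)$, let $u\in\cE_\mu$, and take $r=h\mu$. Then $H=h^{-1}(hD_t-\cP)Bu$ is linear in $u$, satisfies $\|H\|\lesssim\|u\|$, and has bounded support in $t$. Duhamel's formula reads
\begin{equation}\label{duh}
Bu=i\int \mathbf 1_{s<t}\;\cU\big(U(0,s)H(s)\big)\,ds .
\end{equation}

Now carry out this construction for two linearly independent covectors $\xi_1,\xi_2$ at $x_*$, each in its own coordinates. Localized near the base points, the operator
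\[
T:\ v_1\otimes v_2\longmapsto(\cU_1v_1)(\cU_2v_2)
\]
from functions on $\R^2$ to functions on $M$ has the phase $S_1(x,\zeta_1)+S_2(x,\zeta_2)$. The columns of the mixed Hessian of this phase are nonzero and orthogonal to $\xi_1$ and $\xi_2$ respectively, so the Hessian is invertible. Hence $T$ is an elliptic Fourier integral operator of order zero. It quantizes a canonical transformation which sends $\rho_*=(0,0;\zeta_{1*},\zeta_{2*})$ to $(x_*,\xi_1+\xi_2)$. In particular $T$ is bounded on $L^2$. Applying \eqref{duh} in both variables, and then the inequalities of Minkowski and Cauchy--Schwarz in the two time variables, we get
\begin{equation}\label{bil}
\big\|\big((B_1\otimes B_2)\alpha\big)^\flat\big\|\lesssim\|\alpha\| .
\end{equation}

Finally decompose $\alpha$ by a fine microlocal partition of unity in each variable. A sum of two parallel covectors with lengths in $[0.9,1.1]$ has length at most $0.2$ or at least $1.8$. By \eqref{add}, only pieces covered by \eqref{bil} contribute.
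\end{proof}

\subsection{Proof of Theorem \ref{t:riesz}}

Let $\alpha\in\W'\otimes\W'$ be symmetric. Choose $x_*$ with $\chi=1$ near $x_*$, and independent unit covectors $\xi_1,\xi_2$ at $x_*$ such that $|\xi_1+\xi_2|$ is interior to $I$. We use the construction above with $r=1$, and with $B_i$ microlocally equal to the identity near $(x_*,\xi_i)$.

For $u\in\W'$ we have $\|(h^2\Delta+1)u\|=o(h)\|u\|$. So $H$ is $o(1)\|u\|$ microlocally near $(x_*,\xi_i)$. Also, $H$ is microlocalized on the characteristic set of $hD_t-\cP$, on which $(t,z,\zeta)$ are coordinates. Let $Q_i(z,hD_z)$ be a cutoff with very small microsupport which equals the identity near $(0,\zeta_{i*})$. By Egorov's theorem, $Q_iU(0,s)H(s)$ is $o(1)\|u\|$ in $L^2(|s|\le t_0)$ for a small fixed $t_0$. Duhamel's formula, now started at $t=0$, gives
\[
\tilde B_iu:=U(t,0)Q_iU(0,t)B_iu=\cU_i\Gamma_iu+i\int_0^t\cU_i\big(Q_iU(0,s)H(s)\big)\,ds,
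\]
where $\Gamma_iu=Q_i(B_iu|_{t=0})$. The operator $\Gamma_i$ is bounded on $\W'$ by \eqref{duh}, and $\tilde B_i$ is microlocally the identity near $(x_*,\xi_i)$. Put $\beta=(\Gamma_1\otimes\Gamma_2)\alpha$. Estimating the integral terms as in \eqref{bil}, we find
\begin{align}
(\tilde B_1\otimes\tilde B_2)\alpha&=(\cU_1\otimes\cU_2)\beta+o(1)\|\alpha\|,\label{a1}\\
\big((\tilde B_1\otimes\tilde B_2)\alpha\big)^\flat&=T\beta+o(1)\|\alpha\|,\label{a2}
\end{align}
in $L^2$ of fixed neighbourhoods of $(x_*,x_*)$ and of $x_*$.

A covector close to $\xi_1+\xi_2$ is a sum of two unit covectors in exactly one way up to order, and the summands are close to $\xi_1$ and $\xi_2$. Let $B$ be elliptic at $(x_*,\xi_1+\xi_2)$ with sufficiently small microsupport. By \eqref{add}, the symmetry of $\alpha$, and \eqref{a2},
\[
B\alpha^\flat=2BT\beta+o(1)\|\alpha\| .
\]
Since $BT$ is microlocally invertible at $\rho_*$, there is a cutoff $B_0$ on $\R^2$, equal to the identity near $\rho_*$, with $\|B_0\beta\|\lesssim\|B\alpha^\flat\|+o(1)\|\alpha\|$.

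Next choose $B_i'$ elliptic at $(x_*,\xi_i)$, with microsupport so small that $B_i'(1-\tilde B_i)$ and $(B_1'\cU_1\otimes B_2'\cU_2)(1-B_0)$ are $O(h^\infty)$. Theorem \ref{t:djn} in each variable, followed by \eqref{a1}, gives
\[
\|\alpha\|\lesssim\|(B_1'\otimes B_2')\alpha\|\lesssim\|B_0\beta\|+o(1)\|\alpha\|\lesssim\|B\alpha^\flat\|+o(1)\|\alpha\| .
\]
The theorem follows, because $B=B\,\Pi_{\lambda I}\,\chi+O(h^\infty)$. \qed

\smallskip
Taking adjoints in Theorem \ref{t:riesz} and Lemma \ref{l:upper}, we obtain the form in which they will be used.

\begin{corollary}\label{c:dual}
Let $\chi$ be real and as in Theorem \ref{t:riesz}, and let $I\subset[1.2,1.6]$. For large $\lambda$ there is a linear map $G\mapsto V_G$, from real symmetric operators on $\W'$ to real functions in the range of $\Pi_{\lambda I}$, such that
\[
P'\chi V_GP'=G,\qquad \|V_G\|\lesssim\|G\|_{\HS}.
\]
Moreover, for every $V$ in the range of $\Pi_{\lambda I}$ and all $\mu,\mu'\in[0.9\lambda,1.1\lambda]$,
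\begin{equation}\label{hs}
\sum_{|\mu_i-\mu|\le1}\ \sum_{|\mu_k-\mu'|\le1}\langle\chi Ve_i,e_k\rangle^2\lesssim\|V\|^2 .
\end{equation}
\end{corollary}

\section{Quantum ergodicity at the scale of the wavelength}\label{s:qe}

In this section we show that every Gaussian ensemble on $\W'$ which is spread over enough dimensions looks locally like $F$. The dynamical input is a moment bound for the geodesic flow $G^t$.

\begin{theorem}[\cite{MT}]\label{t:mt}
Let $\beta\in(0,1)$ and $p\ge1$. If $s\in C^\beta(S^*M)$ has mean zero for the Liouville measure, then for $T\ge1$
\[
\Big\|\frac1T\int_0^Ts\circ G^t\,dt\Big\|_{L^{2p}(S^*M)}\le C_{p,\beta}\,T^{-1/2}\|s\|_{C^\beta}.
\]
\end{theorem}

In \cite{MT} the normalized moments are shown to converge for each $s$. The dependence on $\|s\|_{C^\beta}$ then follows from the uniform boundedness principle.

Let $\omega\in C_c^\infty(\R^2)$ be real. Let $\tau$ and $\tilde\tau$ be real smooth functions with compact support in one open triangle, with $\tilde\tau=1$ on $\operatorname{supp}\tau$. Define
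\[
Au(x)=\tilde\tau(x)\int\omega(y)\,u\big(\exp_x(h\iota_xy)\big)\,dy,\qquad
Q=\iint\omega(y)\omega(y')J_0(|y-y'|)\,dy\,dy'.
\]
Then $A$ is a semiclassical pseudo-differential operator. If $a$ is its principal symbol, the mean of $|a|^2$ over $S_x^*M$ is $v_0(x)=\tilde\tau(x)^2Q$. For real $u\in L^2(M)$ put
\begin{equation}\label{Phi}
\Phi_\lambda(u)=\int_M\tau(x)\big(e^{iAu(x)}-e^{-Q/2}\big)\,dx .
\end{equation}
This compares the characteristic functional of the rescaled $u$ with that of $F$. After multiplying $\tau$ by a constant we may assume that $\Phi_\lambda$ is $1$-Lipschitz on $L^2(M)$ for all large $\lambda$.

\begin{proposition}\label{p:gauss}
Fix $L>0$. As $\lambda\to\infty$ we have $\E\,\Phi_\lambda(X)\to0$, uniformly over centered Gaussian vectors $X$ in $\W'$ whose covariance $\cC$ satisfies $\tr\cC=1$ and $\|\cC\|\le\ell^L/\lambda$.
\end{proposition}

\begin{proof}
Let $v(x)=\E(AX(x))^2$. Since $\E e^{iAX(x)}=e^{-v(x)/2}$, it is enough to prove $\|v-v_0\|_{L^1}\to0$. By duality we must show that
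\[
\tr(\cC A^*bA)-\int bv_0\,dx\longrightarrow0
\]
uniformly over real measurable $b$ with $|b|\le1$. Write $b=b_0+b_1$, where $b_0=e^{t\Delta}b$ and $t=\ell^{-m}$; the constant $m\geq 1$ is chosen below. Then $\|b_0\|_{C^k}\lesssim_k t^{-k/2}$, and $|\int b_1\kappa|\lesssim t^{1/2}\operatorname{Lip}(\kappa)$ for every Lipschitz function $\kappa$. In particular $\int b_1v_0\to0$.

\emph{Small scales.} Take a Schwartz function $\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and $\hat\rho$ supported near $0$. Let $K$ be the kernel of $A\rho(\sqrt{-\Delta}-\lambda)A^*$. Since $\|\cC\|_{\HS}^2\le\ell^L/\lambda$,
\begin{equation}\label{small}
|\tr(\cC A^*b_1A)|^2\le\frac{\ell^L}{\lambda}\|P'A^*b_1AP'\|_{\HS}^2
\le\frac{\ell^L}{\lambda}\iint b_1(x)b_1(x')K(x,x')^2\,dx\,dx'.
\end{equation}
Put $d=d(x,x')$. By the Hadamard parametrix and stationary phase (see \cite{So}), the kernel of $\rho(\sqrt{-\Delta}-\lambda)$ is $O(\lambda(1+\lambda d)^{-1/2})$. For $d\ge h$ it equals $(\lambda/d)^{1/2}\sum_\pm a_\pm e^{\pm i\lambda d}+O(h^\infty)$, where $|\partial^\alpha a_\pm|\lesssim d^{-|\alpha|}$ and $a_\pm$ is supported within the injectivity radius. The operator $A$ averages over displacements of size $O(h)$. Hence $K^2\lesssim\lambda/d$, and for $d\ge r:=\ell^{-L-1}$,
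\[
K^2=\lambda\big(k_0+\operatorname{Re}(k_1e^{2i\lambda d})\big)+O(h^\infty),
\]
where each derivative of $k_0$ and $k_1$ is bounded by a power of $1/r$.

Split the integral in \eqref{small} smoothly at $d\asymp r$. The part near the diagonal is $O(\lambda r)$. The term $k_0$ contributes $O(\lambda r^{-C}t^{1/2})$. The term $k_1$ contributes $O(\lambda^{1/2}r^{-C})$, by the $L^2$ bound for oscillatory integral operators, since the mixed Hessian of $d$ has rank one. For $m$ large in terms of $L$, the right side of \eqref{small} therefore tends to zero.

\emph{Large scales.} Here we use higher moments as in Zelditch \cite{Z1}, at logarithmic scales as in \cite{Han,HR}. Let $s=b_0|a|^2-\int b_0v_0$, cut off to a neighbourhood of $S^*M$. It is bounded and has mean zero on $S^*M$. It remains to show that $\tr(\cC\Op_h(s))\to0$.

Put $T=\ell^{1/2}$ and $s_T=T^{-1}\int_0^Ts\circ G^{t'}dt'$. Each derivative of $s_T$ is $\lambda^{o(1)}$. The symbol calculus, Egorov's theorem up to time $T$, and the local Weyl law therefore hold for these symbols, with a loss of $\lambda^{o(1)}$ in the remainders (see \cite[\S3]{DG}). We use the local Weyl law in the form
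\[
\|\Op_h(q)\Pi_{[\lambda-1,\lambda+1]}\|_{\HS}^2\lesssim\lambda\|q\|_{L^2(S^*M)}^2+\lambda^{1/2}.
\]
Since $\cC$ lives on $\W'$, conjugation by $e^{it'\sqrt{-\Delta}}$ with $|t'|\le T$ changes it by $O(T\ell^{-2})$ in trace norm. Thus $\tr(\cC\Op_h(s))=\tr(\cC S)+o(1)$, where $S$ is a self-adjoint quantization of $s_T$. For an integer $p$, Jensen's inequality gives
\[
|\tr(\cC S)|^{2p}\le\tr(\cC S^{2p})\le\frac{\ell^L}{\lambda}\|S^pP'\|_{\HS}^2
\lesssim\ell^L\big(\|s_T\|_{L^{2p}(S^*M)}^{2p}+\lambda^{-1/2}\big).
\]
With $\beta=1/(4m)$ we have $\|s\|_{C^\beta}\lesssim\ell^{1/8}$. Theorem \ref{t:mt} then gives $\|s_T\|_{L^{2p}}\lesssim\ell^{-1/8}$, and we conclude by taking $p>4L$.
\end{proof}

\section{Approximate eigenvectors of deformed GOE matrices}\label{s:goe}

A standard GOE matrix is a centered Gaussian real symmetric matrix with $\E G_{ab}G_{cd}=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$. The eigenvectors of $B+G$ are known to be asymptotically Gaussian under regularity assumptions on the spectrum of $B$ \cite{BY,Ben}. We have no such information on $B$, and we need to treat approximate eigenvectors, as Backhausz--Szegedy \cite{BSz} do for random regular graphs. The following lemma provides this. Its last step is Milman's net argument \cite{Mi}.

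\begin{lemma}\label{l:goe}
Given $0<\kappa\le1/10$ and $K\ge1$, there is $C$ with the following property. Let $\eta\ge C$ and $d\le\eta^{5/2}$. Let $B$ be a real symmetric $d\times d$ matrix with $\|B\|\le\eta^2$, and let $G$ be a standard GOE matrix. Let $\Phi:\R^d\to\mathbb C$ be $1$-Lipschitz, with $|\E\Phi(X)|\le\kappa$ for every centered Gaussian vector $X$ whose covariance has trace $1$ and norm at most $\eta^{-2}$. Let $J$ be the largest size of a family of unit vectors $u_j$ such that
\[
|(B+G)u_j|\le K\eta,\qquad|\Phi(u_j)|\ge8\kappa,\qquad\Big|\sum_jt_ju_j\Big|\le2|t|\ \text{ for all }t.
\]
Then $\E J\le C\eta^2$.
\end{lemma}

\begin{proof}
Round the eigenvalues of $B$ to multiples of $\eta$, which replaces $K$ by $K+1$. Then $B=\sum_s\eta s\,p_s$, where the $p_s$ are $O(\eta)$ orthogonal projections, of ranks $d_s\ge1$, with sum $1$. Put
\[
H=B+G,\qquad R=(H-i\eta)^{-1},\qquad m=\E\tr R,\qquad w=\im m\le\eta^{3/2}.
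\]
Let $\Pi$ be the spectral projector of $H$ onto $\{|E|\le(K+1)\eta/\kappa\}$, and put $v_j=\Pi u_j$. Then $|u_j-v_j|\le\kappa$ and $\Pi\lesssim\eta\im R$. Since $\sum|v_j|^2\le4\operatorname{rank}\Pi$,
\begin{equation}\label{rank}
J\le5\operatorname{rank}\Pi\lesssim\eta\im\tr R .
\end{equation}
This proves the lemma when $w\le\eta$. Assume from now on that $w>\eta$.

For a projection $p$, the function $G\mapsto\tr pR$ is Lipschitz for the Hilbert--Schmidt norm, with constant $(\operatorname{rank}p)^{1/2}\eta^{-2}$. By Gaussian concentration, outside an event of probability $O(e^{-c\eta})$,
\begin{equation}\label{conc}
|\tr R-m|\le1,\qquad|\tr p_sR-\E\tr p_sR|\le d_s/w\quad\text{for all }s.
\end{equation}

\emph{Step 1: most $v_j$ are spread over the eigenspaces of $B$.} Put $\Theta(v)=\sum_s|p_sv|^4/d_s$. The third condition on the $u_j$ gives
\begin{equation}\label{theta}
\sum_j\Theta(v_j)\le16\sum_s\frac{\|p_s\Pi p_s\|_{\HS}^2}{d_s}\lesssim\Sigma:=\eta^2\sum_s\frac{\|p_sRp_s\|_{\HS}^2}{d_s}.
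\end{equation}
We claim that $\E\Sigma\lesssim\eta/w$.

Fix $s$, and write $p=p_s$ and $z_s=\eta s-i\eta-m$. Then $|z_s|\ge w$ and $\sum_s|z_s|^{-2}\lesssim(\eta w)^{-1}$. We start from $(\eta s-i\eta)pR=p-pGR$ and integrate by parts in $G$. For fixed matrices $Y,Y'$ one has $\E\tr(GYGY')=\tr Y\tr Y'+\tr(Y^TY')$. This gives first
\[
z_s\,\E\tr pR=d_s+\E\big[(\tr R-m)\tr pR+\tr pR^2\big].
\]
Hence $|\E\tr pR|\le3d_s/w$, and $|\tr pR|\le4d_s/w$ on the event \eqref{conc}. For $F_s=\E\|pRp\|_{\HS}^2=\E\tr(pRp\bar R)$, the same computation gives
\begin{multline*}
z_sF_s=\E\Big[\tr p\bar R+(\tr R-m)\|pRp\|_{\HS}^2+\|Rp\|_{\HS}^2\tr p\bar R\\
+\tr(R^2p\bar Rp)+\tr(\bar RpR\bar Rp)\Big].
\end{multline*}
By Cauchy--Schwarz, the first term and each of the last two are at most $(d_sF_s)^{1/2}$ in absolute value. With $t_s=\E\|Rp_s\|_{\HS}^2$ we obtain
\[
|z_s|F_s\le3(d_sF_s)^{1/2}+F_s+4d_st_s/w+O(e^{-c\eta}).
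\]
Therefore $F_s/d_s\lesssim|z_s|^{-2}+t_s/w^2+e^{-c\eta}$. Since $\sum_st_s=\E\tr R\bar R=w/\eta$, the claim follows.

\emph{Step 2: a spread vector is nearly Gaussian after a random rotation.} Put $n=C_1\eta w$, with $C_1\geq 2$ to be chosen. Call $v$ \emph{spread} if $1-\kappa\le|v|\le1$ and $\Theta(v)\le\kappa^2/n$. Let $O$ be Haar distributed in the group of orthogonal matrices commuting with all $p_s$. We claim that for spread $v$,
\begin{equation}\label{rot}
\mathbb P\big(|\Phi(Ov)|\ge6\kappa\big)\le8e^{-c\kappa^2n}.
\end{equation}
The components of $v$ with $|p_sv|^2>d_s/n$ have total squared norm at most $n\Theta(v)\le\kappa^2$. Delete them and normalize. This produces a unit vector $v'$ with $|v-v'|\le3\kappa$ and $a_s:=|p_sv'|^2\le2d_s/n$.

Let $g_s$ be independent standard Gaussian vectors in the ranges of the $p_s$, and set
\[
X=\sum_s(a_s/d_s)^{1/2}g_s,\qquad X'=\sum_sa_s^{1/2}g_s/|g_s| .
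\]
Then $X'$ has the law of $Ov'$, and $\E|X-X'|^2\le\sum_s2a_s/d_s\lesssim1/\eta$. The event $|X-X'|\le\kappa$ thus has probability at least $1/2$. It depends only on the lengths $|g_s|$, so it is independent of $X'$. Consequently the left side of \eqref{rot} is at most $2\,\mathbb P(|\Phi(X)|\ge2\kappa)$. The covariance of $X$ has trace $1$ and norm at most $2/n\le\eta^{-2}$. So $|\E\Phi(X)|\le\kappa$, and Gaussian concentration gives \eqref{rot}.

\emph{Step 3: the union bound.} On the event \eqref{conc} we have $\operatorname{rank}\Pi\le C_2\eta w$. Whenever this rank bound holds, the spread vectors in the range of $\Pi$ contain a $\kappa$-net with at most $(3/\kappa)^{C_2\eta w}$ points. If $O$ is independent of $H$, then $OHO^T$ has the same law as $H$, and $O$ preserves the set of spread vectors. Choose $C_1$ large in terms of $C_2$ and $\kappa$, and apply \eqref{rot} to the net. We conclude that, outside an event of probability $O(e^{-c\eta})$, every spread vector $v$ in the range of $\Pi$ has $|\Phi(v)|<7\kappa$.

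Outside that event no $v_j$ is spread, and \eqref{theta} gives $J\lesssim n\Sigma$. On the event we use $J\le5d$. Hence $\E J\lesssim n\eta/w+1\lesssim\eta^2$.
\end{proof}

\section{Proof of Theorem \ref{t:berry}}\label{s:proof}

We shall use the following standard fact. A centered Gaussian function with frequencies below $2^{k+1}$ and pointwise variance at most $v$ has supremum $O(k\sqrt v)$, outside an event of probability $O(e^{-ck^2})$. This follows from Bernstein's inequality and a union bound over a net. Together with \eqref{weyl}, it shows that the part of $\sum c_i\gamma_ie_i$ with frequencies in a given subinterval of $[2^k,2^{k+1}]$ is $O(2^{-k/2}k^{-19})$, with gradient $O(2^{k/2}k^{-19})$.

If $R_n$ grows fast enough, the series \eqref{f} therefore converges in $C^{1/2}$ almost surely when summed by dyadic blocks. We may also require that $R_{n+1}>10R_n$, and that
\begin{equation}\label{tail}
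\text{the part of $f$ with $\mu_i\ge R_{n+2}$ has supremum at most $R_{n+1}^{-100}$}
\end{equation}
outside an event of probability $R_{n+1}^{-100}$. One more growth condition is imposed in \S\ref{s:compl}.

Fix $n$ and let $R_n\le\lambda<R_{n+1}$. Until \S\ref{s:compl}, all constants, and the meaning of ``large $\lambda$'', may depend on $\chi_1,\dots,\chi_{n+1}$ but not on the numbers $R_m$. We call an event \emph{likely} if its probability is $1-O(\lambda^{-10})$. Put
\[
\eps=\ell^{-20},\qquad\delta=\ell^{-16},\qquad P=\Pi_{[\lambda-\delta,\lambda+\delta]},\qquad\W=\operatorname{Ran}P,\qquad D=\dim\W+\lambda\delta .
\]
Thus $\lambda\delta\le D\lesssim\lambda$.

\begin{proposition}\label{p:window}
Fix $\Phi_\lambda$ as in \eqref{Phi} and $0<\kappa\le1/10$. Let $N_\lambda$ be the largest number of orthonormal real eigenfunctions of $\Delta_f$ with $|\lambda_j-\lambda|\le\delta/2$ and $|\Phi_\lambda(e^f\phi_j)|\ge9\kappa$. Then for large $\lambda$,
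\[
\E\min(N_\lambda,\lambda^2)\lesssim D\ell^{-2}.
\]
\end{proposition}

The proof occupies the next three subsections.

\subsection{Splitting off a GOE matrix}

At least one of the intervals $I=[1.2,1.35]$ and $I=[1.45,1.6]$ has the property that $\lambda I$ contains no $R_m$. Fix such an $I$. All terms of \eqref{f} with $\mu_i\in\lambda I$ carry the same factor, which we call $\chi$. Let $G$ be $\sigma$ times a standard GOE matrix on $\W$, extended by zero to $\W'$, where
\[
\sigma=c_0\eps\lambda^{1/2}.
\]
Let $V=V_G$ be given by Corollary \ref{c:dual}. The covariance of $\Delta^{-1}V$ has norm $O(\sigma^2\lambda^{-4})$. If the constant $c_0\le1$ is small, this is less than $c_i^2$ for all $\mu_i\in\lambda I$. We may therefore realize $\sum c_i\gamma_ie_i$ as the sum of $\Delta^{-1}V$ and a centered Gaussian series, independent of $G$, with smaller covariance. Accordingly
\[
f=f_1+f_2,\qquad f_1=\chi\Delta^{-1}V,\qquad f_2\text{ independent of }G.
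\]

Let $f^+$ be the part of \eqref{f} with $\mu_i>10\lambda$; it belongs to the series defining $f_2$. Write $f=f^-+f^+$ and $f_2=f_2^-+f^+$, and put $\varrho=e^{2f^+}$. It is likely that
\begin{equation}\label{sup}
\|f^+\|_\infty\lesssim\eps\ell\lambda^{-1/2},\qquad
\|\nabla f^-\|_\infty+\|\nabla f_2^-\|_\infty\lesssim\eps\ell\lambda^{1/2},\qquad
\|V\|\lesssim\sigma D .
\end{equation}
Consider the form
\begin{equation}\label{form}
\int_M\varrho\,\big[(\nabla u-u\nabla w)\cdot(\nabla v-v\nabla w)-Euv\big]\,dx .
\end{equation}
We denote it by $q_E(u,v)$ when $w=f^-$, and by $\tilde q_E(u,v)$ when $w=f_2^-$. The form $\tilde q_E$ is independent of $G$. The functions $\psi_j=e^{f^-}\phi_j$ are orthonormal in $L^2(\varrho\,dx)$, and $q_{E_j}(\psi_j,\cdot)=0$ with $E_j=\lambda_j^2$.

Put $\Lambda_i=\lambda+|\mu_i^2-\lambda^2|$. We give $H^1(M)$ the two Hilbert norms
\[
\|u\|_X^2=\sum_i\Lambda_i\langle u,e_i\rangle^2,\qquad
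\|u\|_Y^2=\|P'u\|^2+\frac{\|(1-P')u\|_X^2}{\eps^2\ell^8\lambda}.
\]
Call $i$ \emph{near} if $0.9\lambda\le\mu_i\le1.1\lambda$ and \emph{far} otherwise. We use the same words for functions spanned by such $e_i$. Then
\begin{equation}\label{emb}
\begin{gathered}
\lambda\|u\|+\|\nabla u\|\lesssim\lambda^{1/2}\|u\|_X\lesssim\lambda\|u\|_Y,\\
\lambda\|u\|+\|\nabla u\|\lesssim\|u\|_X\quad\text{for far }u.
\end{gathered}
\end{equation}
By \eqref{weyl},
\begin{equation}\label{sums}
\sum_{\mu_i\le\lambda^{10}}\frac{e_i(x)^2}{\Lambda_i}\lesssim\ell,\qquad
\sum_{i\text{ far}}\frac{e_i(x)^2}{\Lambda_i^2}\lesssim\lambda^{-2}.
\end{equation}

\begin{lemma}\label{l:form}
It is likely that, for all $0\le E\le2\lambda^2$, both $q_E(u,v)$ and $\tilde q_E(u,v)$ differ from $\langle(-\Delta-E)u,v\rangle$ by $O(\eps\ell^2)\|u\|_X\|v\|_X$.
\end{lemma}

\begin{proof}
Expand \eqref{form}. By \eqref{sup} and \eqref{emb}, the terms which are at least quadratic in $(f^+,\nabla w)$ have norm $O(\eps^2\ell^2)$ as forms on $X$. The linear terms are
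\[
-\int\nabla w\cdot\nabla(uv)+2\int f^+(\nabla u\cdot\nabla v-Euv).
\]
If $u$ or $v$ is far, the same bounds give $O(\eps\ell)$ for their norm.

Suppose that $u$ and $v$ are both near. For $m\le n+1$, the frequencies of $\chi_m(\nabla u\cdot\nabla v-Euv)$ are below $10\lambda$, up to an error $O(h^\infty)$. By this and \eqref{tail}, the second integral is negligible. In an $X$-orthonormal basis the first integral is given by the symmetric Gaussian matrix
\[
W_{ik}=(\Lambda_i\Lambda_k)^{-1/2}\langle\Delta w,e_ie_k\rangle,\qquad i,k\text{ near}.
\]
The covariance of $\Delta w$ has norm $O(\eps^2\lambda)$. For a vector $t$, put $u=\sum t_i\Lambda_i^{-1/2}e_i$. Then by \eqref{sums},
\[
\E|Wt|^2\lesssim\eps^2\lambda\sum_{k\text{ near}}\Lambda_k^{-1}\|e_ku\|^2\lesssim\eps^2\lambda\ell\|u\|^2\le\eps^2\ell|t|^2 .
\]
A symmetric centered Gaussian $d\times d$ matrix satisfies
\[
\mathbb P(\|W\|\ge r)\le2d\exp\big(-r^2/(2\|\E W^2\|)\big),
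\]
see \cite{Tr}; for the use of such inequalities at weak disorder, see \cite{BDH}. Taking $r=\eps\ell^2$ finishes the proof.
\end{proof}

The next lemma says that $f_1$ has little effect apart from producing $G$.

\begin{lemma}\label{l:Z}
Assume \eqref{sup}. The form
\[
Z(u,v)=q_E(u,v)-\tilde q_E(u,v)-\langle GPu,Pv\rangle
\]
does not depend on $E$. As a form on $Y$ it is a sum $Z'+Z''$, with $\|Z'\|_{\HS}\lesssim\eps\ell^5\|V\|$ and $\|Z''\|\lesssim\lambda^{-5}$.
\end{lemma}

\begin{proof}
By Corollary \ref{c:dual}, $\langle GPu,Pv\rangle=\int\chi V\,P'u\,P'v$. Hence
\begin{multline*}
Z(u,v)=\int\chi V\,(uv-P'u\,P'v)+\int(1-\varrho)\nabla f_1\cdot\nabla(uv)\\
+\int\big([\Delta,\chi]\Delta^{-1}V+\varrho\,\nabla f_1\cdot\nabla(f^-+f_2^-)\big)uv .
\end{multline*}
The space $Y$ has an orthonormal basis $y_ie_i$, where $y_i^2\lesssim\lambda/\Lambda_i$ for all $i$, and $y_i^2=\eps^2\ell^8\lambda/\Lambda_i$ when $e_i\notin\W'$. So the squared Hilbert--Schmidt norm of the first integral is at most a constant times
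\[
\eps^2\ell^8\lambda^2\sum_{i,k}\frac{\langle\chi Ve_i,e_k\rangle^2}{\Lambda_i\Lambda_k}.
\]
The pairs of near indices contribute $O(\ell^2\lambda^{-2}\|V\|^2)$ to this sum, as we see by adding \eqref{hs} over unit windows. If $i$ is near and $k$ is far, we use $\Lambda_k\gtrsim\lambda^2$, Parseval's identity in $k$, and \eqref{sums}; this gives $O(\ell\lambda^{-2}\|V\|^2)$. If both are far, we use $2(\Lambda_i\Lambda_k)^{-1}\le\Lambda_i^{-2}+\Lambda_k^{-2}$ and get $O(\lambda^{-2}\|V\|^2)$ in the same way. The first integral thus has the Hilbert--Schmidt norm claimed.

The other two integrals are sums of terms $\int(b\cdot Lu)\,v$ and their transposes. Here $L$ is the identity or $\lambda^{-1}\nabla$, and is bounded from $Y$ to $L^2$ by \eqref{emb}. Since $\|\Delta^{-1}V\|_{H^1}\lesssim\|V\|/\lambda$, the bounds \eqref{sup} and Bernstein's inequality give
\[
\|b\|\lesssim\eps\ell\lambda^{-1/2}\|V\|,\qquad\|b\|_\infty\lesssim\lambda^2 .
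\]
Split $v$ at frequency $\lambda^{10}$. By \eqref{sums}, the squared Hilbert--Schmidt norm of the lower part is at most a constant times
\[
\sum_{\mu_k\le\lambda^{10}}y_k^2\|be_k\|^2\lesssim\lambda\ell\|b\|^2\lesssim\eps^2\ell^3\|V\|^2 .
\]
On the upper part $\|v\|\lesssim\lambda^{-9}\|v\|_Y$, and we put it in $Z''$.
\end{proof}

\subsection{Reduction to the window}

In this subsection we work on the likely event where \eqref{sup} and Lemma \ref{l:form} hold. Let $|E-\lambda^2|\le1.2\lambda\delta$. Then
\begin{equation}\label{gap}
|\mu_i^2-E|\gtrsim\delta\Lambda_i\quad(e_i\notin\W),\qquad
|\mu_i^2-E|\gtrsim\ell^{-2}\Lambda_i\quad(e_i\notin\W').
\end{equation}
Since $\eps\ell^2/\delta=\ell^{-2}$, the form $\tilde q_E$ is invertible on $(1-P)X$, and its inverse has norm $O(1/\delta)$. So each $v\in\W$ has a unique extension $J_Ev$ such that
\[
PJ_Ev=v,\qquad\tilde q_E(J_Ev,u)=0\quad\text{for all }u\in(1-P)X,
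\]
and $\|J_Ev\|_X\lesssim\lambda^{1/2}\|v\|$. Testing this equation against $(1-P')X$ and using the second part of \eqref{gap}, we get $\|(1-P')J_Ev\|_X\lesssim\eps\ell^4\lambda^{1/2}\|v\|$. That is,
\begin{equation}\label{J}
\|J_Ev\|_Y\lesssim\|v\| .
\end{equation}
Define the symmetric operator $B_E$ on $\W$ by $\langle B_Ev',v\rangle=\tilde q_E(J_Ev',J_Ev)$. Then $\|B_E\|\lesssim\lambda$. Since $u-J_EPu\in(1-P)X$,
\begin{equation}\label{schur}
\tilde q_E(u,J_Ev)=\langle B_EPu,v\rangle\qquad\text{for all }u\in X .
\end{equation}
The construction of $B_E$ uses only the bound on $\tilde q_E$ in Lemma \ref{l:form}. We put $B_E=0$ when that bound fails. Then $B_E$ is independent of $G$.

\begin{lemma}\label{l:psi}
For orthonormal eigenfunctions with $|\lambda_j-\lambda|\le\delta/2$,
\[
\|(1-P)\psi_j\|\lesssim\ell^{-2},\qquad\Big\|\sum_jt_j\psi_j\Big\|_Y\lesssim|t| .
\]
\end{lemma}

\begin{proof}
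Put $\Psi t=\sum t_j\psi_j$. Since $\varrho=1+o(1)$, we have $\|\Psi t\|=(1+o(1))|t|$. Let $r$ be the norm of $(1-P')\Psi$ as a map into $X$, so that $\|\Psi t\|_X\lesssim(\lambda^{1/2}+r)|t|$. With $t_j'=(E_j-\lambda^2)t_j$ we have $q_{\lambda^2}(\Psi t,v)=\int\varrho\,(\Psi t')v$ and $|t'|\le2\lambda\delta|t|$. For $v\in(1-P')X$, write $\varrho=1+(\varrho-1)$ and use \eqref{sup} and \eqref{emb}. This gives
\[
|q_{\lambda^2}(\Psi t,v)|\lesssim\delta(r+1)\,|t|\,\|v\|_X .
\]
Lemma \ref{l:form} and \eqref{gap} now yield
\[
\ell^{-2}r\lesssim\eps\ell^2(\lambda^{1/2}+r)+\delta(r+1).
\]
Hence $r\lesssim\eps\ell^4\lambda^{1/2}$, which is the second assertion. For the first, test $q_{E_j}(\psi_j,\cdot)=0$ against $(1-P)X$. This gives $\|(1-P)\psi_j\|_X\lesssim\delta^{-1}\eps\ell^2\lambda^{1/2}$, and we apply \eqref{emb}.
\end{proof}

\subsection{Proof of Proposition \ref{p:window}}

Put
\[
\eta=\frac{\eps^2D}{\delta\ell^2},\qquad\text{so that}\qquad\lambda\ell^{-42}\le\eta=o(\lambda\delta),\qquad(\eta/\sigma)^2\ge\lambda\ell^{-44}.
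\]
The complement of the likely event contributes $O(\lambda^{-8})$ to the expectation. On the likely event, consider a family of eigenfunctions counted by $N_\lambda$. Let $r_j$ be the norm of the functional $Z'(\psi_j,\cdot)$ on $Y$. By Lemmas \ref{l:Z} and \ref{l:psi}, $\sum r_j^2\lesssim\eps^2\ell^{10}\sigma^2D^2$. Hence
\[
\#\{j:r_j>\eta\}\lesssim\ell^{14}\lambda\delta^2\le D\ell^{-2},
\]
and we may discard these indices.

Cover $\{E:|E-\lambda^2|\le1.1\lambda\delta\}$ by $O(\lambda\delta/\eta)$ fixed intervals of length $\eta$. Let $E$ be the center of one of them, and let $j$ be a remaining index with $E_j$ in that interval. For $v\in\W$, \eqref{schur} and the definition of $Z$ give
\[
\langle(B_E+G)P\psi_j,v\rangle=(E_j-E)\int\varrho\,\psi_jJ_Ev\,dx-Z(\psi_j,J_Ev).
\]
By \eqref{J}, the right side is $O(\eta)\|v\|$. Put $u_j=P\psi_j/\|P\psi_j\|$. By Lemma \ref{l:psi}, $u_j$ differs from $e^f\phi_j=\varrho^{1/2}\psi_j$ by $o(1)$ in $L^2$. Therefore
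\[
\|(B_E+G)u_j\|\lesssim\eta,\qquad|\Phi_\lambda(u_j)|\ge8\kappa,\qquad\Big\|\sum_jt_ju_j\Big\|\le2|t| .
\]

We now condition on $B_E$ and apply Lemma \ref{l:goe} to $B_E/\sigma$, $G/\sigma$ and $\eta/\sigma$. Its size hypotheses hold because $\dim\W\lesssim\lambda$ and $\|B_E\|/\sigma\lesssim\lambda^{1/2}\ell^{20}$. Its hypothesis on $\Phi_\lambda$ is Proposition \ref{p:gauss} with $L=44$. So each interval contributes $O(\eta^2/\sigma^2)$ indices in expectation. The total is
\[
O(\lambda\delta\eta/\sigma^2)=O(D\ell^{-2}).
\]
This proves the proposition. \qed

\subsection{Completion of the proof of Theorem \ref{t:berry}}\label{s:compl}

Take a countable family of functions $\tau$ whose span is dense in $L^1(M)$, a countable dense family of functions $\omega$, and all rational $\kappa\in(0,1/10]$. Enumerate the resulting triples. For the first $n$ triples, the constants in Proposition \ref{p:window} do not depend on the numbers $R_m$. Our last growth condition is that $R_n$, for $n\ge2$, be so large that for these triples
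\[
\E\min(N_\lambda,\lambda^2)\le D\ell^{-3/2}\qquad(R_n\le\lambda<R_{n+1}).
\]

Cover $[2^k,2^{k+1}]$ with bounded overlap by intervals $[\lambda-\delta/2,\lambda+\delta/2]$. By Weyl's law the corresponding numbers $D$ add up to $O(4^k)$. For each triple, the random variables
\[
4^{-k}\sum_\lambda\min(N_\lambda,\lambda^2)
\]
therefore have expectations $O(k^{-3/2})$. These are summable in $k$, so the variables tend to zero almost surely. In particular the minimum is eventually equal to $N_\lambda$. By the min-max principle, $\lambda_j^2\asymp j$.

Let $\lambda(j)$ be the center of an interval containing $\lambda_j$. We have shown that almost surely, for every eigenbasis and every triple, the indices $j$ with $|\Phi_{\lambda(j)}(e^f\phi_j)|\ge9\kappa$ have density zero. The usual diagonal argument gives a set $\mathcal A$ of density one along which
\begin{equation}\label{char}
\Phi_{\lambda(j)}(e^f\phi_j)\longrightarrow0
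\end{equation}
for all $\tau$ and $\omega$ in our families.

On each ball $B(0,2R)$, for large $j$, the functions $y\mapsto\phi_j(\exp_x(\iota_xy/\lambda_j))$ solve uniformly elliptic equations in divergence form with bounded coefficients. The average over $x$ of their squared $L^2$ norms on this ball is $O(R^2)$. By the De Giorgi--Nash--Moser estimate, their laws are tight for locally uniform convergence. Since $f$ is continuous and $\lambda(j)/\lambda_j\to1$, the random functions in Theorem \ref{t:berry} have the same limits in law as $y\mapsto(e^f\phi_j)(\exp_x(\iota_xy/\lambda(j)))$.

Approximate $\mathbf 1_U$ in $L^1$ by combinations of the functions $\tau$. Then \eqref{char} shows that every limit $\tilde F$ along $\mathcal A$ satisfies $\E\exp(i\int\omega\tilde F)=e^{-Q/2}$ for all $\omega$ in a dense family. Hence $\tilde F$ has the law of $F$. \qed

\section{Local structure of nodal domains and proof of Theorem \ref{t:nodal}}

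That local convergence gives a lower bound for the nodal count was observed by Ingremeau \cite{I}, following \cite{NS,Bo}. The Faber--Krahn inequality supplies the matching upper bound. We give the full argument.

\subsection{Nodal domains of the random wave}

Almost surely $F$ is smooth, $F(0)\ne0$, and $0$ is a regular value of $F$ (see \cite{NS}). Let $\Omega_0$ be the nodal domain containing the origin, and let $|\Omega_0|\in(0,\infty]$ be its area.

\begin{lemma}\label{l:nu}
We have $\E|\Omega_0|^{-1}=\nu$. Almost surely, if $\Omega_0$ is unbounded then $|\Omega_0|=\infty$.
\end{lemma}

\begin{proof}
By stationarity,
\[
\pi R^2\,\E|\Omega_0|^{-1}=\E\sum_\Omega\frac{|\Omega\cap B(0,R)|}{|\Omega|},
\]
where the sum is over all nodal domains. Each domain contained in the ball contributes $1$. Every other nonzero term is at most $1$ and comes from a domain meeting the circle $|y|=R$. By the Kac--Rice formula, the expected number of zeros on this circle, and hence of such domains, is $O(R)$. This proves the first assertion. The same identity restricted to unbounded domains gives the second.
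\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:nodal}}

Fix $f$, the eigenbasis and $\mathcal A$ as in Theorem \ref{t:berry}. The restriction of $\phi_j$ to a nodal domain has weighted Rayleigh quotient $\lambda_j^2$. Since $f$ is bounded, the Faber--Krahn inequality shows that the domain has area at least $c\lambda_j^{-2}$. Let $\Omega_j(x)$ be the nodal domain containing $x$. Put $\vartheta_j(x)=(\lambda_j^2|\Omega_j(x)|)^{-1}$, and $\vartheta_j(x)=0$ if $\phi_j(x)=0$. Then
\begin{equation}\label{count}
\lambda_j^{-2}N(\phi_j)=\int_M\vartheta_j(x)\,dx,\qquad0\le\vartheta_j\le1/c .
\end{equation}

By Theorem \ref{t:berry} and Skorokhod's representation theorem, there are uniformly distributed points $x_j\in M$, defined on one probability space with $F$, such that the rescaled eigenfunctions $F_j$ at $x_j$ converge to $F$ locally uniformly along $\mathcal A$, almost surely. On bounded sets, the rescaled exponential maps are embeddings with Jacobian $(1+o(1))\lambda_j^{-2}$.

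Every compact connected subset of $\Omega_0$ containing $0$ lies, for large $j$, in the nodal domain of $F_j$ containing $0$. Hence
\[
\limsup\vartheta_j(x_j)\le|\Omega_0|^{-1}.
\]
If $\Omega_0$ is unbounded, the right side is zero by Lemma \ref{l:nu}. If $\Omega_0$ is bounded, its boundary consists of finitely many smooth closed curves across which $F$ changes sign. For small $t>0$, on the boundary of the $t$-neighbourhood of $\Omega_0$, the function $F$ has the sign opposite to that of $F(0)$. The same is true of $F_j$ for large $j$, so its nodal domain stays inside that neighbourhood. Letting $t\to0$ gives $\liminf\vartheta_j(x_j)\ge|\Omega_0|^{-1}$.

In both cases $\vartheta_j(x_j)\to|\Omega_0|^{-1}$. By \eqref{count}, bounded convergence and Lemma \ref{l:nu}, $\lambda_j^{-2}N(\phi_j)\to\nu$ along $\mathcal A$.

Finally, Weyl's law $\lambda_j^2\sim4\pi j$ holds for smooth $f$. It extends to continuous $f$ by uniform approximation and the min-max principle. Thus $N(\phi_j)/j\to4\pi\nu$ along $\mathcal A$. \qed

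\end{document}
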